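# Universality of the maximal-current phase for open ASEP with speed-change reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study open ASEP at a fixed asymmetry, with entry and exit rates that depend on the configuration near the boundary. For reservoirs that respond monotonically to crowding, we show that the solvable description of the maximal-current phase holds all the way up to the phase boundary. On an interval of $N$ sites, the height function stays within $N^{1/2-\kappa}$ of that of a solvable open ASEP beyond the KPZ time scale $N^{3/2}$. The stationary profile converges to the Derrida–Enaud–Lebowitz law, and the stationary current has the universal relative correction $3/(2N)$. On the half-line, the current has Tracy–Widom GSE fluctuations if and only if the reservoir lies in the interior of the maximal-current phase. We assume no smallness, integrability or explicit invariant measure for the boundary dynamics.

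## 1. Introduction

The *maximal-current phase* is the regime in which a driven lattice gas is fed and emptied faster than its bulk can transport particles. It is predicted to be universal [Kr, PS]: once the reservoirs are strong enough, no trace of them should remain on large scales. Consider open ASEP on $N$ sites, with right jumps at rate $1$, left jumps at rate $q<1$, and constant reservoir rates in this phase. Its stationary current and profile satisfy

$$J_N=\frac{1-q}{4}\Big(1+\frac{3}{2N}+o(N^{-1})\Big),\tag{1.1}$$

$$N^{-1/2}\sum_{x\le Nu}\big(\eta_x-\tfrac12\big)\ \Longrightarrow\ \frac{1}{2\sqrt2}\big(\mathbf B_u+\mathbf B^{\rm ex}_u\big),\qquad u\in[0,1].\tag{1.2}$$

Here $\mathbf B$ is a Brownian motion and $\mathbf B^{\rm ex}$ is an independent Brownian excursion. See [DEHP, Sa, BECE] for (1.1) and [DEL, BW] for (1.2). Neither formula involves the reservoir rates.

Independence of the boundary mechanism is best understood under weak asymmetry, where the limit is the open KPZ equation [CS, P, GPS]. Yang [Y] allows rates that depend on the local configuration, provided that both this dependence and the asymmetry are of relative size $N^{-1/2}$.

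At fixed asymmetry, however, the published proofs of (1.1)–(1.2) rest on exact formulas, which are lost once the rates depend on the configuration. Comparison with constant rates does not reach the phase boundary, whose location is no longer explicit. The literature on such reservoirs has concentrated on laws of large numbers; see [Gr, So] and the discussion in [Ba].

*We show that (1.1)–(1.2) hold for every fixed $q\in(0,1)$, throughout the interior of the maximal-current phase, for all finite-range reservoirs that are monotone in the crowding.* The model is the following.

- Particles jump right at rate $1$ and left at rate $q$, subject to exclusion.
- They enter and leave at site $1$ at positive rates $\alpha[\eta]$ and $\gamma[\eta]$, which depend on finitely many sites. A second reservoir acts on holes at site $N$.
- Crowding near a reservoir discourages entry and encourages exit. This feedback may be arbitrarily strong.

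The result also covers every reservoir, monotone or not, whose rates are at least as favorable as those of such a monotone one. It follows from a statement about the dynamics: these reservoirs move the height function by a power of $N$ less than its fluctuations (Theorem 2.5).

The proof compares the system with a *free* process, whose boundary sites are kept full. Suppose the reservoir loses a current of order $t^{1/3}$ by time $t$. We show that an approximate geodesic must then return to the boundary on every time scale. A reflection argument shows that these returns have a cost, so the local losses that pay for them must add up to much more than $t^{1/3}$. A slightly slower reservoir would amplify the local losses and could not carry the maximal current.

The accumulation of a marginal effect over many scales is inspired by the solution of the slow bond problem [BSS], and our union bound is of greedy lattice animal type [CGGK]. Since $q>0$, there are no exact geodesics. We construct approximate ones from the label estimates of Balázs and Seppäläinen [BS], in the spirit of [ACH]. The amplification step combines local modifications as in [AG] with the stirring comparison of [Re, ACG].

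### 1.1. The half-line setting

For constant rates, the half-line current undergoes the Baik–Rains transition [BR] between Gaussian, GOE and GSE fluctuations [BBCW, He]. The effect of changing constant rates at a fixed effective density is studied in [HL]. *For monotone speed-change reservoirs, we show that the Gaussian and GSE regimes are separated by a single critical point, at which the fluctuations have order $t^{1/3}$ and are not GSE.* The Gaussian part is analogous to Ginsburg's theorem for pinned polymers [Gi].

Two questions are left open. We do not identify the critical law, which should be GOE. We also do not treat non-monotone reservoirs up to their own phase boundary.

## 2. The models and results

### 2.1. The case of the half-line

Fix $q\in(0,1)$ and an integer $m\ge1$, and set $j=(1-q)/4$. A *reservoir* is a pair of positive functions $\alpha,\gamma$ of $(\eta_2,\dots,\eta_m)$. The process on $\{0,1\}^{\mathbb Z_{>0}}$ has generator

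$$\mathscr Lf=\sum_{x\ge1}\big[\eta_x(1-\eta_{x+1})+q\eta_{x+1}(1-\eta_x)\big]\big(f(\eta^{x,x+1})-f(\eta)\big)+\big[\alpha(1-\eta_1)+\gamma\eta_1\big]\big(f(\eta^1)-f(\eta)\big),$$

where $\eta^{x,x+1}$ swaps two sites and $\eta^1$ flips site $1$. Its height function satisfies $h(x-1)-h(x)=\eta_x$, and $h_t(x)-h_0(x)$ is the net flux from $x$ to $x+1$. We write $\mathsf Q_t$ for the number of particles at time $t$, starting from the empty configuration.

**Definition 2.1.** Write $\eta\preceq\eta'$ if $\sum_{y=2}^x\eta_y\le\sum_{y=2}^x\eta'_y$ for all $x\le m$. A reservoir is *monotone* if $\alpha$ is non-increasing and $\gamma$ is non-decreasing for $\preceq$.

An example is $\alpha=\theta\exp(-\sum_x u_x\eta_x)$ with $u_2\ge\dots\ge u_m\ge0$ and constant $\gamma$. For monotone reservoirs $\mathsf Q$ is subadditive (Section 3.1), so

$$J(\alpha,\gamma):=\lim_{t\to\infty}\mathsf Q_t/t=\inf_{t>0}\mathbb E\mathsf Q_t/t\le j.$$

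**Definition 2.2.** A monotone reservoir is *subcritical* if $J(\alpha,\gamma)<j$. It is *supercritical* if $J(\alpha-\varepsilon,\gamma)=j$ for some $\varepsilon\in(0,\min\alpha)$, and *critical* otherwise. An arbitrary reservoir is called supercritical if $\alpha\ge\alpha'$ and $\gamma\le\gamma'$ for some supercritical monotone $(\alpha',\gamma')$.

Each monotone family $(\theta\alpha,\gamma)$, $\theta>0$, has exactly one critical value $\theta_c$. It is subcritical below $\theta_c$ and supercritical above. Indeed, $J$ is non-decreasing and upper semicontinuous in $\theta$. It is at most $\theta\max\alpha$, and it equals $j$ for large $\theta$ by comparison with constant rates.

**Theorem 2.3.** *Let $\chi_t=(jt-\mathsf Q_t)\big/\big(2^{-4/3}((1-q)t)^{1/3}\big)$.*

1. *For a subcritical reservoir, $t^{-1/2}(\mathsf Q_t-Jt)$ converges in law to a centered Gaussian with positive variance.*
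2. *For a critical reservoir, $\chi_t$ is tight and has no constant limit point, but it does not converge to the Tracy–Widom GSE law.*
3. *For a supercritical reservoir, $\chi_t$ converges to the Tracy–Widom GSE law.*

The *free process* $\bar\eta$ keeps the *window* $\{1,\dots,m\}$ full. It is the half-line ASEP on $\{m+1,m+2,\dots\}$ with constant rates $\alpha=1$ and $\gamma=0$. Its height function $\bar h$ is defined for $x\ge m$. All processes are run under the basic coupling.

**Theorem 2.4.** *There is $\kappa_0=\kappa_0(q,m)\in(0,1/10)$ with the following property. For every supercritical reservoir and every $D>0$, uniformly over common initial data for $h$ and $\bar h$,*

$$\mathbb P\big(0\le\bar h_s(x)-h_s(x)\le t^{1/3-\kappa_0}\ \text{ for all }s\le t,\ x\ge m\big)\ge1-O(t^{-D}).$$

### 2.2. The case of the interval

On $\{1,\dots,N\}$, one reservoir acts on $\eta$ and a second acts on the reflected configuration $(1-\eta_{N+1-x})_x$. Put $m'=N-m$. The free process now keeps the sites $x\le m$ full and the sites $x>m'$ empty. Let $\operatorname{osc}(h)$ be the maximum minus the minimum of $h(x)+x/2$.

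**Theorem 2.5.** *There is $\kappa>0$ with the following property. Suppose both reservoirs are supercritical, and $h,\bar h$ have common initial data with $\operatorname{osc}(h_0)\le N^{1/2+\kappa}$. Then, for every $D>0$,*

$$\mathbb P\big(0\le\bar h_s(x)-h_s(x)\le N^{1/2-\kappa}\ \text{ for all }s\le N^{3/2+\kappa},\ m\le x\le m'\big)\ge1-O(N^{-D}).$$

In particular, under KPZ scaling all these systems have the same limit points as the solvable one.

#### 2.2.1. Stationary measures

**Corollary 2.6.** *Suppose both reservoirs are supercritical. For some $\kappa'>0$, the stationary measure can be coupled with that of the free process so that*

$$\max_x\Big|\sum_{y\le x}(\eta_y-\bar\eta_y)\Big|\le N^{1/2-\kappa'}$$

*with probability $1-O(N^{-D})$ for every $D$. Moreover, (1.1) holds with error $O(N^{-1-\kappa'})$, and (1.2) holds in the sense of finite-dimensional distributions.*

### 2.3. Outline

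Section 3 develops the couplings and a priori bounds. Section 4 reduces the half-line theorems to a multiscale estimate, Proposition 4.1. Section 5 prepares two ingredients for that estimate, and Section 6 proves it. Sections 7 and 8 treat the interval. The four results that we import, (A1)–(A4), are stated in Appendix A.

### 2.4. Notation

We fix a time horizon $t$ and set $L=\lceil\log^2t\rceil$. On the interval we take $t=N^2$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(t^{-D})$ for every $D$.

We take union bounds over polynomially many such events without comment. This includes events started at the rings of a Poisson clock, by the strong Markov property. We always assume that each clock under consideration rings at most $L/4$ times per unit time interval, which holds w.o.p. The constants $c,C$ may change from line to line.

## 3. Couplings and a priori estimates

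### 3.1. The basic coupling

Bond $x$ joins the sites $x$ and $x+1$, and bond $m$ is called the *edge*. Each bond carries right arrows at rate $1$ and left arrows at rate $q$. These replace $h(x)$ by $\min\{h(x-1),h(x+1)+1\}$ and $\max\{h(x-1)-1,h(x+1)\}$, respectively.

Site $1$ carries entry marks and exit marks, which are Poisson points $(s,u)\in\mathbb R\times[0,C]$. An entry mark fills site $1$ if $u\le\alpha$, and an exit mark empties it if $u\le\gamma$. We use two order properties, together with their mirror images on the interval.

**(P1)** The order $h\le h'$ is preserved if $\alpha\le\alpha'$, $\gamma\ge\gamma'$, and one of the two reservoirs is monotone. This remains true if $h$ is lowered at arbitrary times. On $x\ge m$, the order is also preserved if $h'$ is free and $h$ is any process that obeys the arrows.

Indeed, the arrow maps are monotone, and a mark can break the order only when $h(0)=h'(0)$. In that case $\eta_1=0$ forces $\eta_1'=0$, and $\eta'_1=1$ forces $\eta_1=1$. In both situations $\eta'\preceq\eta$, so the rates are ordered correctly.

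**(P2)** The order $\eta\le\bar\eta$ on $x>m$ is preserved, whatever $\eta$ does in the window. Under this order, $\bar h-h$ is non-increasing in $x\ge m$. Of two ordered free processes, the larger has the smaller current through the edge.

Let $h^a$ and $\bar h^a$ start at time $a$ from the zero height function. Define

$$\mathsf Q(a,b)=h^a_b(0),\qquad \bar{\mathsf Q}(a,b)=\bar h^a_b(m),\qquad \Delta(a,b)=\bar{\mathsf Q}(a,b)+m-\mathsf Q(a,b)\ge0.$$

Let $\mathsf G(a,b)$ be the flux through the edge for ASEP on $\mathbb Z$, started at time $a$ with the sites $x\le m$ occupied. This process uses our arrows on the bonds $x\ge m$, and *new independent* arrows on the bonds $x<m$. By (P1), each of $\mathsf Q,\bar{\mathsf Q},\mathsf G$ is subadditive, and $\mathsf G\le\bar{\mathsf Q}$. For a time interval $I$, put

$$U(I)=\sup_{a\le b\text{ in }I}\{\bar{\mathsf Q}(a,b)-j(b-a)\}.$$

**Lemma 3.1.** *For $s,u\ge1$,*

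$$\mathbb P\big(U([0,s])>us^{1/3}\big)+\mathbb P\big(\mathsf G(0,s)<js-us^{1/3}\big)\le Ce^{-cu}.$$

*Proof.* The step profile lies above a stationary profile of density $1/2$, so the bound for $\mathsf G$ follows from (A2).

Let $M(s)$ be the smallest median of $U([0,s])$. The function $U$ is subadditive over adjacent intervals, and $r\mapsto U([0,r])$ has jumps of size at most one. The strong Markov property gives

$$\mathbb P\big(U([0,s])>n(M(s)+1)\big)\le2^{-n}.$$

Cut $[0,Ks]$ into $K$ equal intervals $I_i$. Then $U([0,Ks])$ is at most $2\max_iU(I_i)$ plus the maximum of $\bar{\mathsf Q}(a,b)-j(b-a)$ over pairs of cut points. By the tightness in (A1),

$$M(Ks)\le C_Ks^{1/3}+2\lceil\log_24K\rceil\,(M(s)+1).$$

Choose $K$ with $2\lceil\log_24K\rceil\le K^{1/3}/2$ and iterate. This gives $M(s)\le Cs^{1/3}$. ∎

Consequently, w.o.p., for all integers $0\le a<b\le t$,

$$|\bar{\mathsf Q}(a,b)-j(b-a)|+m\le L(b-a)^{1/3}.\tag{3.1}$$

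### 3.2. Shielding

Let $\Lambda=(m,m']$ with $m'\le\infty$. Consider two processes $\eta^-,\eta^+$ that obey the arrows inside $\Lambda$ and satisfy $\eta^-\le\eta^+$ there at all times. A *slot* is a site of $\Lambda$ where they differ. We allow any rules at the ends of $\Lambda$, provided that the pair of height functions is Markov and is unaffected by arrows joining two slots.

Put $d=h^+-h^-$, and give the slot at $x$ the label $d(x-1)$. Labels are consecutive, decrease from left to right, and travel with the slots.

**Lemma 3.2.** *The following hold w.o.p. on $[0,t]$.*

*(a) Suppose $d_0(m)\ge L$ and $d_0(m')\le-L$. Let $g$ start from $\min(h^-_0,h^+_0)$ on $[m,m']$. To the left of $\Lambda$ it uses the initial data and rule of $\eta^-$, and to the right those of $\eta^+$. Up to and including the first time that $d(m)<L$ or $d(m')>-L$,*

$$g=h^-\ \text{ on }[0,m],\qquad g\ge\min(h^-,h^+)-L\ \text{ on }[m,m'].$$

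*For the first conclusion, no condition at $m'$ is needed if $m'=\infty$ or if both processes are free at $m'$.*

*(b) Consider a process between $\eta^-$ and $\eta^+$ that differs from $\eta^+$ by one missing particle. While this discrepancy remains in $\Lambda$, it never moves $L$ labels to the right of its initial label. Likewise, one particle added to $\eta^-$ never moves $L$ labels to the left.*

*Proof.* Condition on the trajectory of $(\eta^-,\eta^+)$. The arrows that join two slots are then still Poisson.

Call a slot filled if $g$ has a particle there, and blank otherwise. Initially the labels $\le0$ are filled and the others are blank. Extend this coloring to all of $\mathbb Z$. Whenever two slots are neighbors in space, let a filled label exchange with a blank one at rate $1$ to the right and at rate $q$ to the left.

Each exchange is reversible for the measure proportional to $q^{\#\text{inversions}}$. The configurations with $n$ inversions correspond to the partitions of $n$, so this measure is finite and the number of inversions has an exponential tail. Our initial state has positive mass. In stationarity, the number of inversions jumps from $L-1$ to $L$ at rate at most $CLe^{-cL}$. Hence, w.o.p., there are fewer than $L$ inversions throughout $[0,t]$.

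On this event all labels $\ge L$ are blank and all labels $\le1-L$ are filled. So, up to the stated time, each end of $\Lambda$ acts on $g$ as it acts on the process that $g$ copies there, and the coloring describes $g$. The difference $\min(h^-,h^+)-g$ is at most the number of inversions. If both processes are free at $m'$, that end only removes slots, regardless of their color, which merely switches off some exchanges. This proves (a).

In (b), the label of the discrepancy is a walk whose steps in the stated direction have rate $q$, and whose opposite steps have rate $1$. Compare it with the walk reflected at its starting point, which has a geometric reversible measure, and argue as above. ∎

### 3.3. The loss of current

**Lemma 3.3.** *Let the reservoir be monotone, and let $h,\bar h$ have the same arbitrary initial data. W.o.p., for all $r\le t$ and $x\ge m$,*

$$0\le\bar h_r(x)-h_r(x)\le\Delta(0,r)+2L.$$

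*Proof.* By (P1) and (P2), it suffices to prove the upper bound at $x=m$. Put $\phi(r)=\bar h_r(m)$. Start a reservoir process $h^-$ from the constant $\phi(0)-L$, and suppress each entry that would make $h^-(0)>\phi-L$. Apply Lemma 3.2(a) with $h^+=\bar h$. Since $g\le h$ by (P1), we obtain $h_r(0)\ge h^-_r(0)$.

Let $\sigma$ be the last suppression time up to $r$, or $0$ if there is none. Then $h^-_\sigma(0)=\phi(\sigma)-L$. By (P2), $\eta^-_\sigma$ is dominated by the free process started empty. Therefore

$$h^-_\sigma\ge h^0_\sigma+\phi(\sigma)-\bar{\mathsf Q}(0,\sigma)-L-2m.$$

By (P1), this inequality persists until time $r$. Also, (P2) gives $\phi(r)-\phi(\sigma)\le\bar{\mathsf Q}(0,r)-\bar{\mathsf Q}(0,\sigma)$. Thus $h_r^-(0)\ge\phi(r)-\Delta(0,r)-L-m$, which suffices. ∎

Apply the lemma from time $z$ with initial data $h^a_z$, and note that $\bar h^a_z\le h^a_z+\Delta(a,z)$. W.o.p., for all integers $a\le z\le b$ in $[0,t]$,

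$$\Delta(a,b)\le\Delta(a,z)+\Delta(z,b)+3L.\tag{3.2}$$

Let $\Delta^*(I)$ be the maximum of $\Delta(a,b)$ over integers $a\le b$ in $I$. Let $\mu_k$ be the smallest median of $2^{-k/3}\Delta^*([0,2^k])$.

**Lemma 3.4.** *Let the reservoir be monotone.*

*(a) For each integer interval $I\subset[0,2t]$ of length $2^k$, there is a function $\nu_I$ of the noise in $I$ such that $\mathbb P(\nu_I>n)\le2^{-n}$ and, w.o.p.,*

$$\Delta^*(I)\le\nu_I\,(\mu_k2^{k/3}+CL).$$

*(b) If $J=j$, then $\mathbb E|\mathsf Q(0,s)-js|\le Cs^{1/3}$ for $s\ge1$, and $\sup_k\mu_k<\infty$.*

*Proof.* For (a), cut $I$ at the successive integer times when $\Delta^*$, computed since the previous cut, first exceeds $\mu_k2^{k/3}$. Let $\nu_I$ be one plus the number of cuts. The tail bound is the strong Markov property, and the inequality follows from (3.2).

For (b), we have $\mathbb E\mathsf Q(0,s)\ge js$ and $\mathsf Q(0,s)\le js+m+U([0,s])$. Lemma 3.1 gives the first claim. By subadditivity,

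$$\Delta^*([0,s])\le|\mathsf Q(0,s)-js|+3U([0,s])+3m,$$

which gives the second. ∎

## 4. Reduction of the half-line theorems to a multiscale estimate

The next result is the key estimate. Informally, $2^{-k/3}w_k$ counts the time intervals of length $2^k$ in which an approximate geodesic meets the boundary. The quantity $B_k$ is the current lost in those intervals.

**Proposition 4.1.** *For every $\delta>0$ there is $A=A(\delta,q,m)\ge1$ with the following property. Take a monotone reservoir and a large integer $t$, and put $K=\lceil\log_2t\rceil$. There are random numbers $w_k,B_k\ge0$, for $K/2\le k\le K$, such that with probability at least $1-\delta$ the following hold for all these $k$, where $W_k=\sum_{i\ge k}w_i$:*

$$\Delta(0,t)\le B_k+t^{-1/30}W_k,\tag{4.1}$$

$$W_k\le A(t^{1/3}+B_k),\tag{4.2}$$

$$B_k\le A(\mu_k+t^{-1/30})\,w_k.\tag{4.3}$$

*The threshold for $t$ is uniform over reservoirs with bounded rates. Furthermore, fix $\varepsilon\in(0,\min\alpha)$ with $\varepsilon\le1$, and let $\mathsf Q'$ be the current of $(\alpha-\varepsilon,\gamma)$, coupled as in Lemma 5.2. Then w.o.p.*

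$$L^{-C}B_k\le\mathsf Q(0,t)-\mathsf Q'(0,t)+t^{-1/30}W_k.\tag{4.4}$$

### 4.1. Proof of Theorem 2.4

By (P1), we may assume that the reservoir is monotone.

*Step 1: $t^{-1/3}\Delta(0,t)\to0$ in probability.* Choose $\varepsilon$ with $J(\alpha-\varepsilon,\gamma)=j$. By Lemma 3.4(b) and (4.3), there is $A'$ such that, with probability at least $1-3\delta$, all of (4.1)–(4.4) hold and

$$\mathsf Q(0,t)-\mathsf Q'(0,t)\le A't^{1/3},\qquad B_k\le A'w_k.$$

Combining (4.2) and (4.4) gives $W_k\le L^Ct^{1/3}$.

If $W_k\ge2At^{1/3}$, then (4.2) gives $W_k\le2AA'w_k$, and so $W_{k+1}\le(1-\frac1{2AA'})W_k$. Hence $W_k\le2At^{1/3}$ once $k\ge K/2+O(\log L)$. At least $K/4$ levels remain, and one of them has $w_k\le8At^{1/3}/K$. Now (4.1) gives $\Delta(0,t)=O(t^{1/3}/\log t)$.

*Step 2: $\mu_K\to0$.* Fix an integer $p\ge1$ with $2(p+2)2^{-p/3}\le1/4$. Take $t=2^K$, and cut $[0,t]$ into $2^p$ equal intervals $I_i$. Let $Y$ be the maximum of $t^{-1/3}\Delta(a,b)$ over pairs of cut points. By (3.2),

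$$\Delta^*([0,t])\le t^{1/3}Y+2\max_i\Delta^*(I_i)+6L.$$

With probability at least $3/4$, every $\nu_{I_i}$ is at most $p+2$. Therefore

$$\mathbb P(Y>y)\le\tfrac18\quad\Longrightarrow\quad\mu_K\le y+\tfrac14\mu_{K-p}+CLt^{-1/3}.\tag{4.5}$$

By Step 1, $Y\to0$ in probability. Since the $\mu_k$ are bounded, $\mu_K\to0$.

*Step 3: contraction.* Take $A$ for $\delta=4^{-p}/8$, and set

$$R=\lceil8A^2\rceil,\qquad\mu_*=\frac1{4A^2},\qquad\bar\mu=\max_{K-p-R\le k\le K-p}\mu_k.$$

Suppose $\bar\mu\le\mu_*$ and $K$ is large. Apply Proposition 4.1 between each pair of cut points. By (4.2) and (4.3), $W_{K-p-R}\le2At^{1/3}$. So some level in the range defining $\bar\mu$ has $w_k\le2At^{1/3}/R$. By (4.1) and (4.3), $Y\le\bar\mu/4+Ct^{-1/30}$ with probability at least $7/8$. Thus (4.5) yields

$$\bar\mu\le\mu_*\quad\Longrightarrow\quad\mu_K\le\tfrac12\bar\mu+C2^{-K/30}.\tag{4.6}$$

This implication holds uniformly over all monotone reservoirs with bounded rates.

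By Step 2 and induction, $\mu_K\le C2^{-cK}$, with $c$ depending only on $p$ and $R$. Lemma 3.4(a) then shows that, for a suitable $\kappa_0$ and w.o.p.,

$$\sup_{r\le t}\Delta(0,r)\le\tfrac12t^{1/3-\kappa_0}.\tag{4.7}$$

Lemma 3.3 completes the proof. ∎

### 4.2. Proof of Theorem 2.3

Part 3 follows from Theorem 2.4 and (A1).

For part 2, tightness is Lemma 3.4(b). The variable $-\chi_t$ has non-negative mean and a uniformly integrable positive part, so each of its limit points has non-negative mean. Each limit point also takes negative values, by $\mathsf Q\le\bar{\mathsf Q}+m$ and (A1). So none is constant.

Suppose that $\chi_t$ converged to the GSE law. The ordered variables $\mathsf Q$ and $\bar{\mathsf Q}+m$ would have the same rescaled limit, so $t^{-1/3}\Delta(0,t)\to0$ in probability. By Step 2 and Lemma 3.4(a), we would have $\mathbb P(\Delta^*([0,2^k])>\mu_*2^{k/3})\le1/4$ for all large $k$. For small $\varepsilon$, the reservoir $(\alpha-\varepsilon,\gamma)$ would then have $\mu_k\le\mu_*$ on $p+R$ consecutive large levels, and hence on all later levels by (4.6). This gives $J(\alpha-\varepsilon,\gamma)=j$, which contradicts criticality.

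For part 1, (3.1) and (3.2) give

$$\|\mathsf Q(0,s)+\mathsf Q(s,t)-\mathsf Q(0,t)\|_{L^2}\le Ct^{2/5}$$

for integers $0\le s\le t$. Doubling shows that $\mathbb E\mathsf Q_t=Jt+O(t^{2/5})$.

For $t=nT$, bisect $[0,t]$ repeatedly, as evenly as possible, into blocks of length $T$. The errors within one generation are independent. So $\mathsf Q_t-\mathbb E\mathsf Q_t$ differs in $L^2$ from a sum of $n$ independent centered copies of $\mathsf Q_T$ by at most

$$C\sum_{2^i\le2n}2^{i/2}(t2^{-i})^{2/5}\le Ct^{1/2}T^{-1/10}.$$

Letting $n\to\infty$ and then $T\to\infty$ proves the central limit theorem with some variance $\sigma^2$. It also gives $|(\operatorname{Var}\mathsf Q_T/T)^{1/2}-\sigma|\le CT^{-1/10}$.

Suppose $\sigma=0$. Then $t^{-2/5}(\mathsf Q_t-Jt)$ is tight. Adding entry marks at rate $\varepsilon=t^{-1/2}$ produces a contiguous law on $[0,t]$, so $t^{-2/5}(\mathsf Q^\varepsilon_t-Jt)$ is tight as well. But $\Delta(0,t)\sim(j-J)t$, so Lemma 5.2 gives $\mathsf Q^\varepsilon_t-\mathsf Q_t\ge t^{1/2}L^{-C}$ with probability tending to one. This is a contradiction. ∎

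## 5. Preliminary estimates

The reservoir is monotone throughout this section.

### 5.1. Splitting the current at a given time

**Lemma 5.1.** *W.o.p., for all integers $0\le a<z<b\le t$, there are integers $r\in[a,z]$ and $s\in[z,b]$ such that*

$$\mathsf Q(a,b)\ge\mathsf Q(a,r)+\bar{\mathsf Q}(r,s)+\mathsf Q(s,b)-CL(b-a)^{1/4}.$$

*Proof.* Write $h=h^a$ and $\lambda=b-a$. Let $\bar h$ be the free process started from $h_z$ at time $z$, and put $\phi=\bar h(m)$.

*Choice of $s$.* Let $k=2L+\lceil L\lambda^{1/4}\rceil$ and $s_0=z$. Given $s_i$, set $h^-=h^{s_i}+\phi(s_i)-k$. Let $s_{i+1}$ be the first later integer at which $\phi-h^-(0)\le2L$. Let $s=s_n$ be the last of these times in $[z,b]$.

Until $s_{i+1}$ we have $\phi-h^-(m)\ge L$, so Lemma 3.2(a) applies with $h^+=\bar h$. The resulting process $g$ equals $h^-$ on $[0,m]$. At time $s_{i+1}$ it satisfies $g\ge\bar h-3L$ on $x\ge m$, by (P2). Induction using (P1) gives $h_{s_i}\ge\bar h_{s_i}-3Li$ on $x\ge m$, and $h\ge g-3Li$ during the next stage. The last stage yields

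$$\mathsf Q(a,b)\ge\phi(s)+\mathsf Q(s,b)-k-3Ln.\tag{5.1}$$

Each completed stage satisfies

$$\mathsf Q(s_i,s_{i+1})\ge\phi(s_{i+1})-\phi(s_i)+L\lambda^{1/4}.$$

By (P2) and (3.1),

$$\phi(s)-\phi(z)\ge\bar{\mathsf Q}(a,s)-\bar{\mathsf Q}(a,z)\ge j(s-z)-2L\lambda^{1/3}.$$

Sum over the stages, and use (3.1) and concavity. We get $n\lambda^{1/4}\le(n^{2/3}+2)\lambda^{1/3}$, so $n\le27\lambda^{1/4}$.

*Choice of $r$.* For real $r\in[a,z]$, let $f(r)$ be the edge height at time $s$ of the free process started from $h_r$ at time $r$. Thus $f(a)=\bar{\mathsf Q}(a,s)$ and $f(z)=\phi(s)$.

The function $f$ changes only at edge arrows. It drops by one exactly when the free dynamics leaves a particle at $m+1$ that $\eta_r$ lacks, and this discrepancy survives until time $s$. If there is no drop, take $r=a$.

Otherwise let $r$ be the time of the last drop. Let $\eta^-$ be the free process started empty at time $r$, and let $\eta^+$ be the free process started from $h_{r-}$. The surviving discrepancy begins in the leftmost slot. Slots are never created, and they are removed from the left. By Lemma 3.2(b), at most $L$ of them are removed by time $s$. This number is the difference of the two edge currents, so

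$$\phi(s)=f(r)\ge h_r(m)+\bar{\mathsf Q}(r,s)-L.$$

Rounding $r$ to an integer costs $O(L)$. Combining this with (5.1) proves the lemma. ∎

### 5.2. Extra entries recover a fraction of the loss

**Lemma 5.2.** *Let $\mathsf Q^\varepsilon$ be the current of $(\alpha+\varepsilon,\gamma)$, constructed by adding independent* extra marks *that fill site $1$ at rate $\varepsilon$. Uniformly in $\varepsilon\in(0,1]$, w.o.p., for all integers $0\le a\le b\le t$,*

$$\mathsf Q^\varepsilon(a,b)-\mathsf Q(a,b)\ge\varepsilon L^{-C}\Delta(a,b)-L.$$

*Proof.* Take $a=0$, and consider the slots between $\eta$ and $\bar\eta$, both started empty. At time $b$ there are $D\ge\Delta(0,b)-m$ of them.

*Words and loops.* In each unit time interval, let $x_*$ be the first bond to the right of the edge that carries no arrow. List in order the marks and the arrows to the left of $x_*$, sorting marks into finitely many types according to their effect. Call this list the *word* of the interval.

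Given $x_*$, a word $w$ that uses every bond strictly between $m$ and $x_*$ has probability proportional to $\prod(\text{rates})/|w|!$. Events to the right of $x_*$ are independent of the word and commute with it. W.o.p., all words have length at most $CL$.

A *reset* is an edge arrow that creates a slot, or a left edge arrow that finds $\eta_m=0$ and a slot at $m+1$. After a reset there is a slot at $m+1$. For each window configuration, fix a word of bounded length, called its *loop*, with three parts:

1. left arrows inside the window and exit marks, which empty the window;
2. one extra mark, followed by right arrows on the bonds $1,\dots,m$;
3. entry marks and right arrows inside the window, which restore the configuration.

Loops exist because $q,\alpha,\gamma>0$. A loop that follows a reset leaves $(\eta,\bar\eta)$ unchanged and contains no reset. Call a reset *lucky* if its word continues immediately with the appropriate loop.

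*A subsolution.* We color the slots. A reset makes the slot at $m+1$ white, and the loop following a lucky reset makes it red. An arrow joining a red and a white slot puts the red color at its head.

Add a particle to $\eta$ at each red slot, and normalize heights to vanish at $+\infty$. The resulting process follows the dynamics of $(\alpha+\varepsilon,\gamma)$, except that surplus particles in the wAdd a particle to $\eta$ at each red slot, and normalize heights to vanish at $+\infty$. The resulting process follows the dynamics of $(\alpha+\varepsilon,\gamma)$, except that surplus particles in the window are deleted. The only surplus particles that we keep are those carried to $m+1$ by the loop after a lucky reset. Deletions lower the height function, so (P1) gives

$$\mathsf Q^\varepsilon(0,b)\ge\mathsf Q(0,b)+\#\{\text{red slots at time }b\}.$$

*Comparison with stirring.* Condition on everything except the directions of the arrows joining two slots. These directions are independent, and each is rightward with probability $1/(1+q)>1/2$.

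Order colorings by the number of red slots among the $i$ rightmost, for every $i$. All the operations above are monotone for this order, and a right arrow gives a larger result than a left arrow. So the final number of red slots stochastically dominates the number obtained with fair directions.

A fair direction has the same effect as exchanging the two colors according to an independent fair coin. Trace the final slots backwards through these exchanges to their last resets. We obtain a set $\mathcal P$ of $D$ distinct resets, and each lucky member of $\mathcal P$ yields a red slot.

*Counting lucky resets.* Reduce each word by deleting, after every reset, the maximal run of the appropriate loop. Condition on the reduced words, the bonds $x_*$, the events to their right, and the coins. This determines $\mathcal P$, and the original words are conditionally independent.

The words that reduce to $w$ have total probability at most

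$$\sum_{i\ge0}\binom{|w|+i}{i}C^i\frac{|w|!}{(|w|+i)!}=e^C$$

times that of $w$. Inserting one loop after a given reset multiplies the probability of $w$ by at least $c\varepsilon(|w|+C)^{-C}$. Hence each reset is lucky with conditional probability at least $\varepsilon L^{-C}$.

The set $\mathcal P$ meets at least $D/(CL)$ different words. Choose one member from each of them and apply Chernoff's bound. ∎

## 6. Proof of Proposition 4.1

### 6.1. The tree of contacts

A dyadic subinterval of $[0,2^K]$ has *level* $k$ if its length is $2^k$. We build a tree of dyadic intervals, in which each node contains an integer interval called its *cluster*. The cluster of the root is $[0,t]$.

Suppose a node has cluster $[a,b]$ and midpoint $z$. If $a<z<b$, apply Lemma 5.1. Keep both children, with clusters $[a,r]$ and $[s,b]$, and call $[r,s]$ a *gap*. Otherwise keep one child containing $[a,b]$, with the same cluster.

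Let $n_k$ be the number of nodes at level $k$. Their clusters and the gaps created above them partition $[0,t]$ into $2n_k-1$ *pieces*. Define

$$S_k=\sum_{i\ge k}n_i,\qquad w_k=2^{k/3}S_k,\qquad B_k=\sum_{\text{clusters }p}\Delta(p).$$

The splitting errors add up to at most $CL\sum_{i>k}n_i2^{i/4}\le CL2^{-k/12}W_k$. Since $k\ge K/2$, we have, w.o.p.,

$$\sum_{\text{gaps}}\bar{\mathsf Q}(p)+\sum_{\text{clusters}}\mathsf Q(p)+2Ln_k\le\mathsf Q(0,t)+t^{-1/30}W_k.\tag{6.1}$$

Subadditivity of $\bar{\mathsf Q}$ now gives (4.1). To obtain (4.4), use subadditivity of $\mathsf Q'$. On gaps we have $\mathsf Q'\le\bar{\mathsf Q}+m$. On clusters, Lemma 5.2 and $\mathsf Q'\le\mathsf Q$ give $\mathsf Q'\le\mathsf Q-L^{-C}\Delta+L$. Summing and using (6.1) proves (4.4).

### 6.2. A union bound over trees, and the proof of (4.3)

Let $I^+$ be the union of $I$ and the next dyadic interval of the same level. Suppose that $X_I\ge0$ depends only on the noise in $I^+$, and that $\mathbb Ee^{2X_I}\le2$. We claim that, for some $u=u(\delta)$, with probability at least $1-\delta/10$,

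$$\sum_{\text{nodes }I\text{ of level }i}X_I\le uS_i\qquad\text{for every tree and every level }i.\tag{6.2}$$

There are at most $3^S$ trees down to level $i$ with $S$ nodes, and $S\ge K-i+1$. For each such tree, separate the even and odd intervals of level $i$ and apply Cauchy–Schwarz. This gives $\mathbb E\exp(\sum X_I)\le2^S$. So (6.2) fails with probability at most $\sum_{S\ge1}S(6e^{-u})^S$, which proves the claim.

Taking $X_I=c\nu_I$ and using Lemma 3.4(a) gives (4.3).

### 6.3. Proof of (4.2)

*Step 1: many pieces are good.* For $i\ge k$, each node of level $i$ contains an endpoint of a piece. Merging consecutive pieces of length at most $2^i$, we find

$$n_i\le C\Big(1+\sum_p\min(1,2^{-i}|p|)\Big).$$

Multiply by $2^{i/3}$ and sum over $i$. This gives

$$W_k\le C_0\Big(t^{1/3}+\sum_p\min\big(|p|^{1/3},\,2^{-2k/3}|p|\big)\Big)\tag{6.3}$$

with an absolute constant $C_0\ge1$. Put $\vartheta=1/(8C_0)$. The pieces with $|p|\le\vartheta2^k$ contribute at most $W_k/4$ to the right side of (6.3).

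For any other piece $p$, take the smallest $i\ge k$ with $|p|\le2^i$. Assign $p$ to a node $I$ of level $i$ that contains its left endpoint. Then $p\subset I^+$ and $|p|\ge\vartheta|I|$. Each node receives at most $1+1/\vartheta$ pieces.

Call $I$ *bad* if $\bar{\mathsf Q}(a,b)<j(b-a)-M|I|^{1/3}$ for some $a\le b$ in $I^+$. By subadditivity,

$$\bar{\mathsf Q}(a,b)-j(b-a)\ge\bar{\mathsf Q}(I^+)-j|I^+|-2U(I^+).$$

So Lemma 3.1 shows that $\mathbb P(I\text{ is bad})\to0$ as $M\to\infty$, uniformly in $I$.

Given any $\lambda>0$, we may therefore choose $M$ so that (6.2) applies to $X_I=\lambda\mathbf 1\{I\text{ is bad}\}$. The pieces assigned to bad nodes then contribute at most $C_0(1+1/\vartheta)(u/\lambda)W_k$ to (6.3). Choose $\lambda$ so that this is at most $W_k/4$.

Call the remaining pieces *good*. We have shown that

$$W_k\le2C_0\Big(t^{1/3}+\sum_{p\text{ good}}|p|^{1/3}\Big),\tag{6.4}$$

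and every good piece satisfies $\bar{\mathsf Q}(p)\ge j|p|-M'|p|^{1/3}$, where $M'=M\vartheta^{-1/3}$.

*Step 2: reflection.* Start the sites $x\le m-1$ full at time $a$, keep site $m$ empty, and run the new arrows from the definition of $\mathsf G$. Let $\tilde{\mathsf Q}(a,b)$ be the resulting flux. By particle–hole symmetry, it has the law of $\bar{\mathsf Q}(a,b)$. It is independent of the $\sigma$-field $\mathcal F$ generated by the original noise, which determines the pieces.

By (P1), $\mathsf G\le\min(\bar{\mathsf Q},\tilde{\mathsf Q}+1)$. Subadditivity then gives

$$\mathsf G(0,t)\le\sum_p\bar{\mathsf Q}(p)-\sum_p\big(\bar{\mathsf Q}(p)-\tilde{\mathsf Q}(p)-1\big)_+.$$

Good pieces have length at least $\vartheta t^{1/2}$, and the GSE law has unbounded support. So, by (A1), for each good piece,

$$\mathbb P\big(\tilde{\mathsf Q}(p)\le j|p|-(M'+2)|p|^{1/3}\,\big|\,\mathcal F\big)\ge c(M')>0.$$

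Take conditional expectations and use (6.1). This yields

$$c(M')\sum_{p\text{ good}}|p|^{1/3}\le\mathsf Q(0,t)-\mathbb E[\mathsf G(0,t)\mid\mathcal F]+B_k+t^{-1/30}W_k.$$

By Lemma 3.1, the positive parts of $\mathsf Q(0,t)-jt$ and $jt-\mathsf G(0,t)$ have means $O(t^{1/3})$. So the difference of the first two terms on the right is at most $C_\delta t^{1/3}$, with probability at least $1-\delta/10$. Insert this into (6.4) and absorb the term $t^{-1/30}W_k$. We obtain (4.2). ∎

## 7. The case of the interval: proof of Theorem 2.5

Fix $\delta\in(0,1/10)$, and set

$$\tau=N^{3/2-\delta},\qquad u=\frac{N}{100\tau},\qquad H=uN=\frac{N^{1/2+\delta}}{100}.$$

Let $b$ be the height function of the stationary ASEP on $\mathbb Z$ with density $1/2+u$, run with our arrows and with $b_0(0)=0$. Since $u^2\tau=H/100$, (A2) gives, w.o.p.,

$$|b_s(x)-js+x/2+ux|\le H/50\qquad(0\le x\le N,\ s\le\tau).\tag{7.1}$$

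By (P1), a full-line process that starts below the free process stays below it. Using density $1/2$, we find that any free process satisfies, w.o.p., for $s\le N^2$,

$$\bar h_s(x)+x/2\ge\min_y\big(\bar h_0(y)+y/2\big)+js-CL(s^{1/3}+N^{1/2}).\tag{7.2}$$

Write $\bar{\mathsf Q}^N$ and $\mathsf Q^N$ for the interval versions of $\bar{\mathsf Q}$ and $\mathsf Q$, with a free right end.

### 7.1. The two ends do not interact before time $\tau$

**Lemma 7.1.** *W.o.p., $\bar{\mathsf Q}^N(0,s)\le\bar{\mathsf Q}(0,s)$ for all $s\le\tau$. Consequently, w.o.p., for all $s\le N^2$,*

$$\bar{\mathsf Q}^N(0,s)\le js+CL\big(N^{1/2}+sN^{-1+2\delta/3}\big).\tag{7.3}$$

*Proof.* Let $h^-$ be the free process on the interval started from $0$. Let $h^+$ be the free process on the half-line started from $b_0+H/2$. In Lemma 3.2(a), $g$ is then a free half-line process with $g_0\le0$. So $h^-(m)=g(m)\le\bar{\mathsf Q}$, up to the first time that a condition on $d$ fails.

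We check that neither condition fails by time $\tau$. At $m$, (7.1) gives $h^+_s(m)\ge js+H/3$, while $h^-_s(m)\le\bar{\mathsf Q}(0,s)\le js+o(H)$. At $m'$, (7.2) gives $h^-_s(m')\ge js-N/2-o(H)$. By (P2) and (7.1),

$$h^+_s(m')\le h^+_0(m)+\bar{\mathsf Q}(0,s)-b_s(m)+b_s(m')\le js-N/2-H/3.$$

This proves the first claim. The second follows by subadditivity over blocks of length $\tau$ and Lemma 3.1. ∎

### 7.2. Proof of Theorem 2.5

By (P1), we may assume that both reservoirs are monotone. Take $\delta=\kappa_0$, $\kappa=\delta/4$ and $E=\tau^{1/3-\kappa_0}$.

*One reservoir.* Suppose first that the right end is free. The proof of Lemma 3.3 applies without change, and bounds $\bar h-h$ by $\bar{\mathsf Q}^N+m-\mathsf Q^N+2L$. We have $\mathsf Q^N\ge\mathsf Q$ by (P1). So Lemma 7.1 and (4.7) give, for any initial data, w.o.p.,

$$\bar h_s-h_s\le E\qquad(s\le\tau).\tag{7.4}$$

By reflection, the same holds if the left end is free instead.

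*Two reservoirs, up to time $\tau$.* Suppose that, after a constant is subtracted,

$$h_0(x)+x/2\ge-H/100\ \text{ for all }x,\qquad h_0(x)+x/2\le H/100\ \text{ for }x\in\{m,m'\}.\tag{7.5}$$

Let $y=\lfloor N/2\rfloor$. Obtain $h^-_0$ by emptying the sites $x>y$, and $h^+_0$ by filling the sites $x\le y$, in both cases keeping $h_0(y)$ fixed. Then $h_0=\min(h^-_0,h^+_0)$.

Run $h^-$ with the left reservoir and a free right end. Run $h^+$ with a free left end and the right reservoir. By (P2) we have $\eta^-\le\eta^+$, and the process $g$ of Lemma 3.2(a) is $h$.

By (7.1) and (7.5), $h_0^+\ge b_0+H/3$. So (7.4) gives $h^+_s(m)\ge js+H/4$, whereas Lemma 7.1 gives $h^-_s(m)\le js+H/50$. Thus $d(m)\ge L$ up to time $\tau$, and by reflection $d(m')\le-L$. Since $h_0^\pm\ge h_0$, Lemma 3.2(a) and (7.4) yield

$$h_s\ge\min(h^-_s,h^+_s)-L\ge\bar h_s-2E\qquad(s\le\tau).$$

*Iteration.* By (7.2), (7.3) and its mirror image, $\bar h_s-js$ satisfies (7.5) for all $s\le N^{3/2+\kappa}$, because $\kappa+2\delta/3<\delta$. Here we extend $\bar h_s$ to $[0,N]$ by its lowest extension.

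Apply the previous step with initial data $\bar h_{i\tau}$, for each $i$. By (P1), the errors add. Their sum is at most

$$4N^{\kappa+\delta}E=4N^{1/2-7\delta/12+\delta^2}\le N^{1/2-\kappa}.\qquad∎$$

## 8. Proof of Corollary 2.6

Fix $\delta=\kappa/8$. By (A3), a stationary free process has $\ell/2+O(L\sqrt\ell)$ particles in every interval of length $\ell$, at all times up to $N^2$, w.o.p. We first show that the free process forgets its initial data. For the open TASEP, Schmid [Sc] proves mixing through coalescence of geodesics in a strip. The next lemma replaces that argument by a comparison of two strips.

**Lemma 8.1.** *W.o.p., at time $T=N^{3/2+6\delta}$, any two free processes differ in at most $N^{1/2-\delta/3}$ sites.*

*Proof.* By attractiveness and reflection, it suffices to compare the process $\eta^{\rm f}$ started full with a stationary process $\bar\eta$. The number of discrepancies between them never increases.

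Consider these processes on $\{1,\dots,n\}$, where $N^{1/3}\le n\le N$. Put $n'=\lceil n^{1-\delta}\rceil$ and $y=n-n'$. Suppose that the system of size $n'$ has at most $D'$ discrepancies after time $T'$, w.o.p. We claim that the system of size $n$ has at most $D'+CL\sqrt{n'}$ discrepancies after time $T'+n^{3/2+5\delta}$. A bounded number of such steps reaches $n'\le N^{1/3}$, where $D'=n'$ and $T'=0$ are allowed. So the claim implies the lemma.

On $(y,n]$, the process $\eta^{\rm f}$ lies below the free process on $(y,n]$ started full. So after time $T'$, at most $D'+CL\sqrt{n'}$ discrepancies lie to the right of $y$.

Take a later time block $[s_0,s_1]$ of length $T_1=n^{3/2+2\delta}$. Let $f(s)$ be the height at the left end, at time $s_1$, of the free process on $\{1,\dots,y\}$ started from $\bar h_s$ at time $s$. As in Lemma 5.1, $f$ is non-increasing. It drops at time $s$ exactly when $\bar\eta_s$ has a particle at $y$ that the shorter system lacks, and this discrepancy is absorbed at the left end by time $s_1$.

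Suppose that $f$ drops, and let $s$ be its last drop. Apply Lemma 3.2(b) on $\{1,\dots,y\}$, with $\eta^-$ the shorter system started at $s-$ and with $\eta^+=\eta^{\rm f}$. The extra particle begins in the rightmost slot and is absorbed on the left. So all but $L$ of the initial slots are absorbed on the left.

The other initial slots are the discrepancies between $\eta^{\rm f}$ and $\bar\eta$ in $\{1,\dots,y\}$. Since $s$ is the last drop, the left currents of $\eta^-$ and $\bar\eta$ differ by one. Hence at most $D'+CL\sqrt{n'}+L+1$ discrepancies between $\eta^{\rm f}$ and $\bar\eta$ remain at time $s_1$.

It remains to find a block with $X=f(s_0)-f(s_1)>0$. Condition on a state at time $s_0$ with $\operatorname{osc}\le CL\sqrt n$. Compare both systems with stationary ones using (P1). By (A3),

$$\mathbb EX\ge(\bar J_y-\bar J_n)T_1-CL\sqrt n\ge cn^{1/2+\delta}.$$

By (7.2) and (7.3), $X\le n^{1/2+3\delta}$ w.o.p., and $X$ is always bounded by a Poisson variable of mean $T_1$. So each block succeeds with conditional probability at least $cn^{-2\delta}$. W.o.p., one of $\lfloor n^{3\delta}\rfloor$ consecutive blocks succeeds. ∎

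*Proof of Corollary 2.6.* Start $h$ from its stationary measure, and let $\hat h$ be the free process with the same initial data. Let $\bar h$ be a stationary free process. Shift it vertically so that $\min_{[m,m']}(h_0-\bar h_0)=0$, and let $x_0$ be a point where the minimum is attained.

We first show that $h$ is flat enough for Theorem 2.5. That theorem, applied with initial data $\bar h_0$, together with (P1), gives

$$\bar h_T-N^{1/2-\kappa}\le h_T\le\hat h_T.$$

On the longer side of $x_0$, compare $\hat h$ with the free process that has an end at $x_0$. By (7.3) or its mirror image,

$$\hat h_T(x_0)\le h_0(x_0)+jT+N^{1/2+7\delta}.$$

With (7.2), this gives $\hat h_T(x_0)-\bar h_T(x_0)\le2N^{1/2+7\delta}$. By Lemma 8.1, $\hat h_T-\bar h_T$ varies by at most $N^{1/2-\delta/3}$ across the interval. Hence $\operatorname{osc}(h_T)\le N^{1/2+\kappa}$ w.o.p. By stationarity, the same holds for $h_0$.

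Theorem 2.5 therefore applies to $h_0$, and gives $|h_T-\hat h_T|\le N^{1/2-\kappa}$. By Lemma 8.1, the pair $(\eta_T,\bar\eta_T)$ is the required coupling, with $\kappa'=\delta/4$. Then (A4) gives (1.2).

The coupling also shows that $\mathbb E\operatorname{osc}(h_0)\le CL\sqrt N$. By Theorem 2.5 and (P1), the mean currents of $h$ and $\bar h$ over time $N^{3/2+\kappa}$ differ by at most $CL\sqrt N$. So

$$|J_N-\bar J_{N-2m}|\le CLN^{-1-\kappa},$$

and (A3) gives (1.1). ∎

## Appendix A. Estimates for the solvable models

**(A1) The half-line current** [He, Theorem 1.1]. Suppose the rates are constant, with $\gamma\ge0$ and $\alpha-\gamma>(1-q)/2$. Then $\chi_t$ converges to the Tracy–Widom GSE law. This applies in particular to the free process.

**(A2) Stationary tails** [LS]. Let $b$ be the height function of the stationary ASEP on $\mathbb Z$ with density $\rho\in[1/4,3/4]$ and $b_0(0)=0$. Its mean is $\mathbb Eb_s(x)=(1-q)\rho(1-\rho)s-\rho x$. At $x_s=\lfloor(1-q)(1-2\rho)s\rfloor$,

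$$\mathbb P\big(|b_s(x_s)-\mathbb Eb_s(x_s)|\ge us^{1/3}\big)\le Ce^{-cu}\qquad(s,u\ge1).$$

The tail proved in [LS] is stronger in the moderate deviation range, and beyond that range the bound follows from Poisson tails. The spatial increments of $b_s$ are Bernoulli, so moving from $x_s$ to $x$ adds an error of at most $L|x-x_s|^{1/2}$, w.o.p.

**(A3) The free stationary measure** [Sa, BECE]. On $n$ sites, the stationary probability of $\eta$ is $Z_n^{-1}\langle V,X_1\cdots X_nV\rangle$. Here $V\in\ell^2$, each $X_i$ is $1+\mathbf d$ or $1+\mathbf d^*$ according to $\eta_i$, and $\|\mathbf d\|\le1$. The normalization and the current are

$$Z_n=\int_0^\pi(2+2\cos\varphi)^nw(\varphi)\,d\varphi,\qquad\bar J_n=(1-q)\frac{Z_{n-1}}{Z_n},$$

where $w\ge0$ is smooth and even, and vanishes to exactly second order at $0$. By Laplace's method, each configuration has probability at most $Cn^{3/2}2^{-n}$, and

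$$\bar J_n=j\Big(1+\frac3{2n}+O(n^{-2})\Big).$$

**(A4) The free stationary profile** [BW]. For the free process, (1.2) holds in the sense of finite-dimensional distributions.
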